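# The half-harmonic map heat flow into spheres does not blow up in finite time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the half-harmonic map heat flow from the line or the circle into a round sphere is globally smooth, with no smallness, symmetry or degree assumption. This proves a conjecture of Sire, Wei and Zheng. The result also holds for the Plateau flow on any compact surface with boundary, and for maps into Grassmannians and the classical compact groups. On the disc we also show that the flow has a unique weak limit as $t\to\infty$.

## 1. Introduction

Let $N$ be a closed submanifold of a Euclidean space, let $P^T$ be its tangent projection, and let $\Lambda=(-\partial_x^2)^{1/2}$. The half-harmonic map heat flow
$$\partial_tu=-P^T(u)\Lambda u\tag{1}$$
is the gradient flow of the energy $E(u)=\frac12\|u\|_{\dot H^{1/2}}^2$ of Da Lio and Rivière [DR]. It is energy-critical. On the boundary of a compact Riemannian surface $\Sigma$, one replaces $\Lambda$ by the Dirichlet-to-Neumann operator $\Lambda_\Sigma$ and obtains Struwe's *Plateau flow*. For the unit disc, $\Lambda_\Sigma=\Lambda$.

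**Previous results.** Global regularity is known for small data; see Melcher–Sakellaris [MS], Wettstein [We] and Koch–Melcher [KM]. For large data on the disc, Struwe [St] constructed a global weak solution that is smooth for $t>0$ except at finitely many space-time points, where bubbles may form (see also [We]). It converges weakly along a sequence of times. Wright [Wr] proved uniqueness of weak solutions with nonincreasing energy. Rupflin, Struwe and Wright [RSW] treated general surfaces with an evolving metric, again allowing finitely many singular times.

Sire, Wei and Zheng [SWZ] constructed solutions $\mathbb R\to\mathbb S^1$ that blow up in infinite time, and conjectured that finite-time blow-up does not occur. Struwe [St] asked for examples of finite-time blow-up. The question is recorded as open, even for the target $\mathbb S^1$, in the December 2026 paper [KMNR].

**New results.** Let $\mathcal G$ be the set of Hermitian $d\times d$ matrices with $U^2=I$. Call $N$ *admissible* if, up to a similarity of its ambient space, it is $V\cap\mathcal G\subset V$, where $V$ is a real vector space of Hermitian matrices closed under $(Y,Z)\mapsto YZY$. The following targets are admissible.

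- Every sphere $\mathbb S^n$. Take for $V$ the span of $n+1$ anticommuting Hermitian involutions.
- Real, complex and quaternionic Grassmannians, embedded by orthogonal projections $\Pi$. Take $U=2\Pi-I$.
- The groups $O(n)$, $U(n)$ and $Sp(n)$. Take $U=\begin{pmatrix}0&g\\g^*&0\end{pmatrix}$.

Call a map *regular* if it is bounded, has finite energy, and has derivative in $H^k$ for all $k$. On a circle this just means smooth. A solution is regular on a time interval $J\ni t_0$ if $u(t_0)$ is regular and $u-u(t_0)\in C^1(J;H^k)$ for all $k$.

**Theorem 1.** *Let $N$ be admissible. For every regular $u_0:\mathbb R\to N$, equation (1) has a unique regular solution on $[0,\infty)$. The same holds for the Plateau flow on any smooth compact Riemannian surface with boundary.*

In particular, Struwe's weak solutions into spheres are smooth for all $t>0$.

**Theorem 2.** *On the unit disc, the solution converges as $t\to\infty$ to a half-harmonic map, strongly in $L^2$ and weakly in $H^{1/2}$, without passing to a subsequence.*

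We make no claim about other targets.

**Method.** To treat general surfaces, we use an idea in Da Lio and Pigati's work on the stationary problem [DP]: $\Lambda_\Sigma$ is the half-Laplacian on each boundary circle plus a smoothing operator, so it suffices to study (1) with a smooth forcing term. In that work, regularity is governed by the commutator of the Hilbert transform with a projection-valued map.

We use the spectrum of a similar commutator. The Lax pair of Gérard and Lenzmann for half-wave maps [GL1], and its interaction with the shift [GL2], lead to a trace identity. From it we derive a scale-invariant, one-sided Łojasiewicz inequality that holds for any number of bubbles (§3). In §4 we compare a singular solution with a bubble-free one. The inequality shows that their $L^2$ distance is almost constant near a suitable extremal time, which gives a contradiction.

The use of such inequalities for flows goes back to Simon and, in the presence of bubbles, to Topping [T]. We also use an analytic cut-off in the style of Jones and Bourgain, and a version of Schonbek's Fourier splitting.

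## 2. Preliminaries

Let $X$ be a circle of length $|X|$, or the line with $|X|=\infty$. Matrices carry the inner product $\operatorname{Re}\operatorname{tr}YZ^*$. We write $\|\cdot\|_p$ for the $L^p$ norm, $\|\cdot\|=\|\cdot\|_2$, $S_\rho=e^{-\rho\Lambda}$ and $\{Y,Z\}=YZ+ZY$. Constants $C$ depend only on $d$ unless stated otherwise.

Tangent vectors to $\mathcal G$ at $U$ anticommute with $U$, and normal vectors commute with $U$. The tangent projection is
$$P_UY=\tfrac12(Y-UYU).$$
The nearest-point projection onto $\mathcal G$ is $h\mapsto\operatorname{sgn}h$, which is smooth on invertible Hermitian matrices. Since $\operatorname{sgn}h$ is an odd polynomial in $h$, this projection preserves $V$. Hence $V\cap\mathcal G$ is a submanifold of $V$ with tangent projection $P_U|_V$.

Calderón's commutator theorem [C] states that
$$\|\Lambda(af)-a\Lambda f\|\le C\|a'\|_\infty\|f\|.\tag{2}$$
By scaling, $C$ is independent of $|X|$. With $\mathcal Ff(\xi)=\int_Xe^{-ix\xi}f\,dx$, the triangle inequality for the symbol $|\xi|$ and Cauchy–Schwarz give
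$$|\mathcal F(\Lambda(af)-a\Lambda f)|\le C\|a'\|\|f\|,\qquad |\mathcal F[f,\Lambda f](\xi)|\le C|\xi|\|f\|^2.\tag{3}$$
For bounded $a$ on the line, obtain the first bound by cutting $a$ off at large distance. The same estimates hold for multiplication by $a$ on the right.

Define
$$Q(a,b)(x)=\frac1{2\pi}\int_{\mathbb R}\frac{(a(x)-a(y))(b(x)-b(y))}{(x-y)^2}\,dy,$$
so that $2Q(a,b)=(\Lambda a)b+a\Lambda b-\Lambda(ab)$. For $\mathcal G$-valued $U$,
$$(1-P_U)\Lambda U=Q(U,U)U=UQ(U,U),\qquad\|Q(U,U)\|_1\le CE(U).\tag{4}$$

We measure oscillation at scale $\rho$ by $\omega_f(\rho)=\rho^{-1/2}\|f-S_\rho f\|$. By Plancherel,
$$\omega_f(\rho)\le\min\big(\rho^{-1/2}\|f\|,\ \|f\|_{\dot H^{1/2}},\ \rho^{1/2}\|f'\|\big),\qquad
\|S_\rho f\|_{\dot H^j}\le C_j\rho^{1/2-j}\omega_f(\rho)\quad(j\ge1).\tag{5}$$
If $E(f)<\infty$, then $\omega_f$ is continuous and tends to $0$ as $\rho\to0$.

We study the forced equation
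$$U_t=-P_U(\Lambda U+F),\qquad U(x,t)\in\mathcal G,\tag{6}$$
where $F$ is Hermitian and lies in $C([0,T];H^k)$ for all $k$. It is invariant under the scaling $U\mapsto U(\lambda x,\lambda t)$, $F\mapsto\lambda F(\lambda x,\lambda t)$.

**Lemma 3.** *(a) For regular data, (6) has a unique local regular solution. It can be continued as long as $\|U\|_{\dot H^{3/4}}$ stays bounded. If the data and $F$ take values in $V$, so does $U$.*

*(b) Let $|X|\ge1$ and $j\ge1$. If $\|U\|_{\dot H^{3/4}}\le1$ and $\|F\|_{H^j}\le1$ for $t\in[\frac12,1]$, then $\|U(1)\|_{\dot H^j}\le C_j$.*

*Proof.* By (4), equation (6) reads
$$U_t+\Lambda U=\mathcal N(U):=\tfrac12\{Q(U,U),U\}-\tfrac12(F-UFU).$$
We first solve this among Hermitian maps.

For $s\ge0$ put $\|a\|_{(s)}=\|a\|_\infty+\|a\|_{\dot H^{3/4}}+\|a\|_{\dot H^{s+3/4}}$. The symbol of $Q$ is $\frac12(|\xi|+|\zeta|-|\xi+\zeta|)\le|\xi|^{1/2}|\zeta|^{1/2}$. The embedding $\dot H^{1/4}\subset L^4$ therefore gives
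$$\|Q(a,b)\|\le C\|a\|_{\dot H^{3/4}}\|b\|_{\dot H^{3/4}},\qquad\|Q(a,b)\|_{H^s}\le C_s\|a\|_{(s)}\|b\|_{(s)}.$$
Splitting $a$ into low and high frequencies also gives $\|af\|_{H^s}\le C_s\|a\|_{(s)}\|f\|_{H^s}$.

Thus $v\mapsto\mathcal N(U_0+v)$ is Lipschitz on bounded sets from $H^{s+3/4}$ to $H^s$. Since $S_t$ gains $\beta$ derivatives at cost $t^{-\beta}$, Picard iteration gives a unique local solution with $U-U_0\in C_tH^{3/4}$. In Duhamel's formula we may take $\beta=7/8$, gaining $1/8$ of a derivative at each step. This proves regularity and, for $\mathcal G$-valued solutions, the continuation criterion and (b). The iterates stay in $V$ by polarization of $YZY\in V$.

It remains to check the constraint. Put $Z=U^2-I$ and $Q=Q(U,U)$. Direct computation gives
$$Z_t+\Lambda Z=[U,Q]U+QZ+\tfrac12\{Q,Z\}+\tfrac12(ZFU+UFZ),\qquad2[U,Q]=[Z,\Lambda U]-[U,\Lambda Z].$$
Since $[U,Z]=0$, (2) gives $\|[U,\Lambda Z]\|\le C\|U'\|_\infty\|Z\|$. Gronwall's inequality in $L^2$ yields $Z=0$. ∎

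**Lemma 4.** *Given $E_0,\delta>0$, there is $\varepsilon_1>0$ with the following property. Let $\theta\le|X|$, and let $W_0:X\to\mathcal G$ be regular with $E(W_0)\le E_0$. Suppose that*
$$\sup_{\rho\le\theta}\omega_{W_0}(\rho)\le\varepsilon_1,\qquad\theta^{j+1/2}\|F(t)\|_{\dot H^j}\le\varepsilon_1\quad(0\le j\le4,\ 0\le t\le\theta).$$
*Then the solution $W$ of (6) with data $W_0$ is regular on $[0,\theta]$, and*
$$\|W(t)\|_{\dot H^j}\le\delta t^{1/2-j}\qquad(j=1,2,3).\tag{7}$$

*Proof.* By (5) and interpolation, $t^{1/4}\|S_tW_0\|_{\dot H^{3/4}}\le C(E_0)\varepsilon_1^{1/2}$. Also $\|\mathcal N(W)\|\le C\|W\|_{\dot H^{3/4}}^2+\|F\|$. By Duhamel's formula, $y(t)=\sup_{s\le t}s^{1/4}\|W(s)\|_{\dot H^{3/4}}$ satisfies
$$y\le C(E_0)\varepsilon_1^{1/2}+Cy^2,\qquad y(0)=0.$$
By continuity, $y\le2C(E_0)\varepsilon_1^{1/2}$, so $W$ exists on $[0,\theta]$. Lemma 3(b), rescaled, gives $\|W(t)\|_{\dot H^4}\le Ct^{-7/2}$. Interpolation gives (7) for small $\varepsilon_1$. ∎

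**Lemma 5.** *Let $U:X\to\mathcal G$ have finite energy, let $r\le|X|$, and suppose $\omega=\omega_U(r)$ is sufficiently small. Put $h=S_rU$. Then $W=\operatorname{sgn}h$ is regular, and*
$$r^{-1/2}\|W-h\|+\|W-h\|_{\dot H^{1/2}}+r^{1/2}\|W'\|+r\|W'\|_\infty\le C\omega.$$

*Proof.* The function $\operatorname{dist}(h,\mathcal G)$ has $L^2$ norm at most $\omega r^{1/2}$. By (5), its derivative has $L^2$ norm at most $C\omega r^{-1/2}$. Its supremum is therefore at most $C\omega$. So $W$ is well defined and $|W'|\le C|h'|$. The bounds follow from (5) and interpolation. ∎

## 3. A one-sided quantization inequality

**Proposition 6.** *Let $U:X\to\mathcal G$ be regular and $p\in\mathcal G$. Suppose that $\phi=U-p$ satisfies $\|\phi\|\le M$, where $M>0$. For $0<\eta\le1$ put*
$$\tau=P_U\Lambda U,\qquad\alpha=M\|\tau\|,\qquad\gamma=\frac{\alpha^{1/2}}\eta+\frac{\|\min(|\phi|,\eta)\|}M.$$
*Then there is an integer $k$ such that*
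$$|E(U)-\pi k|\le C\alpha,\qquad E(U)-\pi k\le C\gamma^{1/3}\alpha.\tag{8}$$
*On the unit circle, the same $k$ satisfies $E(U)-\pi k\le C\|\tau\|^{7/6}$.*

*Proof.* The inequalities (8) are scale invariant. The case of the line follows from that of circles. Indeed, replace $U$ by $\operatorname{sgn}(p+\chi_n\phi)$, where $\chi_n$ is a cut-off at scale $n$. These maps converge to $U$ in $H^1$. Then periodize with period tending to infinity. The half-Laplacian of a test function is $O(x^{-2})$, so all quantities in (8) converge. The integers $k$ stay bounded, so we may pass to the limit.

We therefore work on the unit circle. We use normalized measure for the $L^p$ norms, which changes only constants.

**Step 1: the operators.** Let $z=e^{ix}$. On $L^2(X;\mathbb C^d)$, let $H$ be $+1$ on frequencies $n\ge0$ and $-1$ on frequencies $n<0$. Let $\Pi_0$ be the projection onto constants. Functions act by multiplication. Put
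$$\tilde H=zH\bar z=H-2\Pi_0,\qquad\Omega=HU,\qquad\tilde\Omega=\tilde HU=z\Omega\bar z=(1-2\Pi_0)\Omega.$$
The operators $\Omega$ and $\tilde\Omega$ are unitary. They and their inverses are bounded on $L^4$ and $L^8$, uniformly in $U$. With $c(\zeta)=\frac12(\zeta+\zeta^{-1})$, set
$$A=c(\Omega)=\tfrac12\{H,U\},\qquad K=\Omega-\Omega^{-1}=[H,U].$$
The operator $A$ is self-adjoint and commutes with $H$. The operator $K$ has a smooth kernel, and $K^*K=4(1-A^2)$. Computing the Hilbert–Schmidt norm of $K$ from the Fourier coefficients $\hat U(n)$ gives
$$\operatorname{Tr}(1-A^2)=\sum_n|n||\hat U(n)|^2=E(U)/\pi.$$
Let $k$ be the number of eigenvalues of $1-A^2$ that exceed $\frac12$. All eigenvalues lie in $[0,1]$, so
$$|E(U)/\pi-k|\le2\operatorname{Tr}A^2(1-A^2),\qquad E(U)/\pi-k\le4\operatorname{Tr}A^4(1-A^2).\tag{9}$$

**Step 2: a trace identity.** Define
$$\mathcal B=\tfrac12\big(U\circ\Lambda+\Lambda\circ U-(\Lambda U)\big).$$
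Its Fourier matrix is $\frac12(|n|+|m|-|n-m|)\hat U(n-m)$, which vanishes unless $nm>0$. Hence both $\mathcal B$ and $\bar z\mathcal B$ commute with $H$. Since $U^2=I$, we have $[\mathcal B,U]=\frac12[U,(\Lambda U)]=U\tau$. Also $\bar z\circ\Lambda\circ z-\Lambda=H$. Consequently
$$[\mathcal B,\Omega]=\Omega\tau,\qquad[\bar z\mathcal B,\Omega]=\Omega\bar z\tau,\qquad\bar z\mathcal Bz-\mathcal B=A.$$
For $n\in\mathbb Z$ it follows that
$$(\tilde\Omega^n-\Omega^n)\mathcal B=[\mathcal B,\Omega^n]-z[\bar z\mathcal B,\Omega^n]=\sum_{j=1}^n(\Omega^j-\tilde\Omega^j)\tau\Omega^{n-j},\tag{10}$$
where $\sum_{j=1}^n$ means $-\sum_{j=n+1}^0$ if $n<0$.

Let $G$ be a Laurent polynomial divisible by $1-c^2$. Then $G(\Omega)$ is smoothing, so cyclicity of the trace gives
$$\operatorname{Tr}AG(\Omega)=\operatorname{Tr}\big(G(\tilde\Omega)-G(\Omega)\big)\mathcal B.$$
We have $\Omega-\tilde\Omega=-2\Pi_0\tilde\Omega$. Hence $\Omega^j-\tilde\Omega^j$ is the image of $-2y(x^j-y^j)/(x-y)$ under the linear substitution $x^my^l\mapsto\Omega^m\Pi_0\tilde\Omega^l$. Insert this in (10), take traces and sum over $j$. We obtain
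$$\operatorname{Tr}AG(\Omega)=\sum_{j,l}\kappa_{jl}\operatorname{Tr}(\tau\Omega^j\Pi_0\tilde\Omega^l),$$
where $\kappa$ is the Laurent polynomial
$$\kappa(x,y)=\sum_{j,l}\kappa_{jl}x^jy^l=\frac{-2y}{x-y}\left(xG'(x)-y\,\frac{G(x)-G(y)}{x-y}\right),\qquad\kappa(x,x)=-x(xG)''(x).\tag{11}$$
Let operators act on matrix functions column by column, so that $\Omega^jI$ is a matrix function. The identity becomes
$$\operatorname{Tr}AG(\Omega)=\int\operatorname{tr}(\tau\mathcal W),\qquad\mathcal W=\sum_{j,l}\kappa_{jl}(\Omega^jI)(\tilde\Omega^{-l}I)^*.\tag{12}$$

**Step 3: the two-sided bound.** Call a matrix function *controlled* if it has the form $a+h$, with $a$ constant and
$$|a|\le C,\qquad\|h\|\le CM,\qquad\|h\|_4\le CM^{1/2}.$$
Since $\phi$ is bounded, this class is preserved by $U$, $H$ and $\Pi_0$. We only use finitely many fixed operations, so all constants are uniform.

The functions $\Omega^jI$ and $\tilde\Omega^{-l}I$ are controlled, with constant parts $p^j$ and $(-p)^l$. Therefore $\|\mathcal W-\kappa(p,-p)\|\le CM$. Since $G$ has double zeros at $\pm1$, (11) gives $\kappa(p,-p)=0$. Taking $G=c(1-c^2)$ in (12), we get
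$$\operatorname{Tr}A^2(1-A^2)\le C\alpha,\qquad\text{and hence}\qquad\|AK\|_{L^2\to L^2}\le C\alpha^{1/2}.\tag{13}$$
With (9), this proves the first inequality in (8). For the second we may now assume $\gamma\le1$.

**Step 4: approximate fourth roots of unity.** Call $f$ *negligible*, and write $f\equiv0$, if
$$\|f\|\le C\gamma^{1/3}M,\qquad\|f\|_4\le C\gamma^{1/3}M^{1/2}.$$
This class is preserved by $U$, $H$, $\Pi_0$, and by right multiplication by bounded constant matrices. The product of a negligible and a controlled function has $L^2$ norm at most $C\gamma^{1/3}M$. We claim that
$$(\Omega^4-1)I\equiv0,\qquad(\tilde\Omega^4-1)I\equiv0.\tag{14}$$

Let $\Phi$ be the holomorphic function in the disc with $\operatorname{Re}\Phi=|\phi|$ on the circle and $\Phi(0)$ real. Put $\chi=(1+\Phi/\eta)^{-1}$. Then $\chi$ is bounded and holomorphic, and
$$\|1-\chi\|\le2M/\eta,\qquad|\chi\phi|\le\min(|\phi|,\eta).$$
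Since $H\chi=\chi$, we have $K(\chi I)=(H-1)(\chi\phi)$. Splitting $I=(1-\chi)I+\chi I$ and using (13), we obtain
$$\|AKI\|\le C\gamma M.\tag{15}$$
Also $\|AKI\|_8\le C\|\phi\|_8\le CM^{1/4}$. The inequality $\|f\|_4\le\|f\|^{1/3}\|f\|_8^{2/3}$ shows that $AKI\equiv0$. As $\Omega^4-1=2\Omega^2AK$, the first claim follows. The second is proved in the same way, using $\tilde H\bar\chi=-\bar\chi$.

**Step 5: the one-sided bound.** Take $G=c^3(1-c^2)$. It has triple zeros at $\pm i$ and double zeros at $\pm1$. By (11), $\kappa$ vanishes at every pair of fourth roots of unity except $(1,1)$ and $(-1,-1)$.

Put $q=\frac12c(1+c)$, which equals $1$ at $\zeta=1$ and vanishes at the other fourth roots. Modulo the ideal $(x^4-1,\,y^4-1)$, the polynomial $\kappa$ is a linear combination of $q(x)q(y)$ and $q(-x)q(-y)$. By (14), the part in the ideal contributes at most $C\gamma^{1/3}M$ to $\|\mathcal W\|$. The other two terms are exchanged by $U\mapsto-U$. By (9) and (12), it therefore suffices to show that
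$$\|fg^*\|\le C\gamma^{1/3}M,\qquad\text{where } f=q(\Omega)I,\quad g=q(\tilde\Omega)I.\tag{16}$$

The operator $q(\Omega)$ is self-adjoint and commutes with $H$. So $f$ has only frequencies $\ge0$, and its mean $a=\Pi_0f$ is Hermitian. Likewise, $g$ has only frequencies $\le0$.

By (14), $\Omega f\equiv f$, and hence
$$(\tilde\Omega-1)f\equiv-2a.\tag{17}$$
Because $\Omega=(1-2\Pi_0)\tilde\Omega$, we can write $f$ as a finite sum $\sum_j(\tilde\Omega^jI)a_j$ with bounded constant matrices $a_j$. By (14), $q(\tilde\Omega)\tilde\Omega^jI\equiv g$. Thus
$$q(\tilde\Omega)f\equiv g\sum_ja_j\equiv q(\tilde\Omega)\tilde\Omega f.$$
Applying $q(\tilde\Omega)$ to (17) now gives $ga\equiv0$.

Write $1-q=(\zeta-1)q_1$, with $q_1$ a Laurent polynomial. By (17),
$$f\equiv g\sum_ja_j-2\big(q_1(\tilde\Omega)I\big)a.$$
Apply the projection $\Pi_>$ onto positive frequencies, which annihilates $g$. This gives $f\equiv f_1a$, where $f_1=I-2\Pi_>q_1(\tilde\Omega)I$ is controlled. Finally,
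$$fg^*=(f-f_1a)g^*+f_1(ga)^*,$$
which proves (16).

For the last assertion, take $M=2\sqrt d$. Then (13) directly gives (15), and its analogue for $\tilde\Omega$, with $\gamma$ replaced by $\|\tau\|^{1/2}$. The rest of the argument is unchanged. ∎

We next replace the constant $p$ by a slowly varying map.

**Corollary 7.** *Let $U,W:X\to\mathcal G$ be regular, and suppose that $\phi=U-W$ satisfies $\|\phi\|\le M$. Put*
$$b=\|W'\|_\infty,\qquad\sigma=P_U\Lambda\phi,\qquad\alpha=M\|\sigma\|+bM^2,$$
*and define $\gamma$ by the formula in Proposition 6. Then for some integer $k$,*
$$|E(\phi)-\pi k|\le C\alpha,\qquad E(\phi)-\pi k\le C\gamma^{1/3}\alpha+CbM^2.$$

*Proof.* Solve $g'=\frac12W'Wg$ with $g(0)=I$. The matrix $\frac12W'W$ is skew-Hermitian, and its commutator with $W$ is $W'$. So $g$ is unitary and $g^*Wg=p:=W(0)$.

On a circle of length $L$, the principal logarithm $Y$ of $g(L)$ commutes with $p$ and satisfies $|Y|\le C|g(L)-I|\le CbL$. Replacing $g$ by $ge^{-xY/L}$ makes it periodic. In all cases $|g'|\le Cb$.

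Put $U_1=g^*Ug=p+g^*\phi g$. By (2), $\|\Lambda U_1-g^*(\Lambda\phi)g\|\le CbM$. Hence
$$\|P_{U_1}\Lambda U_1\|\le\|\sigma\|+CbM,\qquad|E(U_1)-E(\phi)|\le CbM^2.$$
Now apply Proposition 6 to $U_1$. ∎

## 4. No finite-time blow-up

**Theorem 8.** *Let $T<\infty$. Every regular solution of (6) on $[0,T)$ extends to a regular solution on $[0,T]$.*

*Proof.* Suppose that $U$ does not extend.

**Step 1: the lost energy is quantized.** We have $\frac d{dt}E(U)=-\|U_t\|^2-\langle F,U_t\rangle$. So $\int_0^T\|U_t\|^2<\infty$, and $E(U(t))$ has a finite limit as $t\uparrow T$. There is therefore a finite-energy map $w:X\to\mathcal G$ such that $U(t)-w\to0$ in $L^2$ and weakly in $\dot H^{1/2}$. The limit
$$\ell=\lim_{t\uparrow T}E(U(t)-w)=\lim_{t\uparrow T}E(U(t))-E(w)$$
exists. We set $U(T)=w$.

Choose $t_n\uparrow T$ with $\theta_n\|U_t(t_n)\|^2\to0$, where $\theta_n=T-t_n$. Let $W_n=\operatorname{sgn}S_{\theta_n}w$ and $\phi_n=U(t_n)-W_n$. Since $\|U(t_n)-w\|=o(\theta_n^{1/2})$, Lemma 5 and (6) give
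$$\|\phi_n\|=o(\theta_n^{1/2}),\quad\|P_{U(t_n)}\Lambda\phi_n\|=o(\theta_n^{-1/2}),\quad\|W_n'\|_\infty=o(\theta_n^{-1}),\quad E(\phi_n)\to\ell.$$
By Corollary 7, $\ell\in\pi\mathbb Z$.

**Step 2: a comparison solution.** From now on, constants may also depend on $E_0=1+\sup_tE(U(t))$. They do not depend on the parameters chosen below.

Fix a small $\delta>0$. Then fix $0<\varepsilon\le\delta$, much smaller than the number $\varepsilon_1(E_0,\delta)$ of Lemma 4. Put $\beta=(2/(\varepsilon\delta))^4$.

Move the origin of time close to the singular time, and call the new singular time $\theta$. We can arrange that $\theta\le|X|$ and that, for $0\le j\le4$ and $0<\rho\le\theta$,
$$\theta^{j+1/2}\sup_t\|F\|_{\dot H^j}\le\varepsilon,\qquad
D^2:=\int_0^\theta\|U_t\|^2\le\frac{\varepsilon^2}{16\beta},\qquad
\omega_w(\rho)+\|w-S_\rho w\|_{\dot H^{1/2}}\le\frac\varepsilon2.\tag{18}$$
Write $U_0=U(0)$. By (5),
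$$\omega_{U_0}(\rho)\le\varepsilon/2+D(\theta/\rho)^{1/2}\qquad(\rho\le\theta).$$
Since $U$ does not extend, Lemma 4 shows that $\omega_{U_0}$ exceeds $\varepsilon$ somewhere in $(0,\theta]$. Hence there is a largest $r<\theta$ with $\omega_{U_0}(r)=\varepsilon$, and it satisfies $4\beta r\le\theta$.

Let $h=S_rU_0$ and $W_0=\operatorname{sgn}h$. On $[r,\theta]$ we have $\omega_h\le\omega_{U_0}\le\varepsilon$. On $(0,r]$ we have $\omega_h\le C\varepsilon$ by (5). Lemma 5 then gives $\omega_{W_0}\le C\varepsilon$ on $(0,\theta]$, and $E(W_0)\le E_0$. By Lemma 4, the solution $W$ of (6) with data $W_0$ and the same $F$ is regular on $[0,\theta]$ and satisfies (7).

Put $\phi=U-W$ and $m(t)=\|\phi(t)\|$. The function $m$ is continuous on $[0,\theta]$. Since $\|W_t\|\le2\delta t^{-1/2}$,
$$m(t)\le C\delta(r+t)^{1/2}.\tag{19}$$

**Step 3: an extremal time.** Apply (5) to $U_0=(U_0-U(\beta r))+\phi(\beta r)+W(\beta r)$:
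$$\varepsilon=\omega_{U_0}(r)\le\beta^{1/2}D+r^{-1/2}m(\beta r)+\delta\beta^{-1/2}\le\frac\varepsilon2+r^{-1/2}m(\beta r).$$
Thus $(\beta r)^{1/4}m(\beta r)\ge r^{3/4}/\delta$.

Let $t_1\in(0,\theta]$ maximize $t^{1/4}m(t)$. All the preceding bounds are scale invariant, so we rescale to $t_1=1$. Then $|X|\ge\theta\ge1$. With $M=m(1)>0$, we have $r^{3/4}\le\delta M\le C\delta^2(1+r)^{1/2}$. For small $\delta$ this forces $r\le1$. Therefore
$$m(t)\le Mt^{-1/4}\quad(0<t\le\theta),\qquad M\le C\delta,\qquad r\le\delta M.\tag{20}$$
Put $t_2=\min(2,\theta)$. We will show both that $m(t_2)\le2^{-1/4}M$ and that $m(t_2)$ is close to $M$.

**Step 4: relative energy.** Put $Y=\Lambda W+F$ and $B=\frac14[W,Y]$. Then $B$ is skew-Hermitian and $W_t=-P_WY=[B,W]$. By (7), (18) and Sobolev's inequality,
$$\|Y\|\le C\delta t^{-1/2},\qquad\|W'\|_\infty+\|Y\|_\infty\le C\delta t^{-1},\qquad\|B'\|_\infty\le C\delta t^{-2}.$$
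With $\sigma=P_U\Lambda\phi$, equation (6) gives
$$\phi_t=-\sigma-Z+[B,\phi],\qquad Z=P_UY+[B,U].$$
The field $Z$ is tangent to $\mathcal G$ at $U$. It also equals $(P_U-P_W)Y+[B,\phi]$, so $\|Z\|\le C\delta m/t$. It follows that
$$|\langle\Lambda\phi,Z\rangle|=|\langle\sigma,Z\rangle|\le C\delta\|\sigma\|m/t,\qquad\|\phi_t\|\le\|\sigma\|+C\delta m/t.$$
The operator $\operatorname{ad}_B=[B,\cdot\,]$ is skew-adjoint, so (2) gives
$$|\langle\Lambda\phi,[B,\phi]\rangle|=\tfrac12|\langle\phi,[\Lambda,\operatorname{ad}_B]\phi\rangle|\le C\delta m^2/t^2.$$
Hence $\frac d{dt}E(\phi)\le-\frac12\|\sigma\|^2+C\delta M^2t^{-5/2}$. For a suitable constant $C_1$, the function
$$e(t)=E(\phi(t))-\ell+C_1\delta M^2t^{-3/2}$$
therefore satisfies $e'\le-\frac12\|\sigma\|^2$.

As $t\uparrow\theta$, weak convergence gives $E(\phi(t))\to\ell+E(w-W(\theta))\ge\ell$. So $e>0$, and for $\frac14\le t<t_2$,
$$\int_t^\theta\|\sigma\|^2\le2e(t),\qquad\int_t^{t_2}\|\phi_t\|^2\le4e(t)+C\delta^2M^2.\tag{21}$$

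**Step 5: a first dissipation bound.** Let $\frac18\le t<1$, and write
$$\phi=S_1\phi+(1-S_1)(U-w)+(1-S_1)w-(1-S_1)W.$$
By (7), (18) and (20), $\|\phi\|_{\dot H^{1/2}}\le\|U-w\|_{\dot H^{1/2}}+C\delta$. If $\delta$ is small and the origin of time was chosen close enough to the singular time, this gives
$$E(\phi(t))\le\ell+1\qquad(\tfrac18\le t<1).\tag{22}$$
Since $\ell\in\pi\mathbb Z$, it follows that $E(\phi)-\ell\le\operatorname{dist}(E(\phi),\pi\mathbb Z)$. Corollary 7, with $2M$ in place of $M$, yields
$$e\le C_2(M\|\sigma\|+M^2)\qquad\text{on }[\tfrac18,\tfrac14].$$
Suppose that $e(\frac14)>2C_2M^2$. By monotonicity, $e\le2C_2M\|\sigma\|$ throughout this interval. Then $(1/e)'\ge(8C_2^2M^2)^{-1}$, so $e(\frac14)\le64C_2^2M^2$. In either case $e(\frac14)\le CM^2$, and (21) gives
$$\int_{1/4}^{t_2}\big(\|\sigma\|^2+\|\phi_t\|^2\big)\,dt\le CM^2.\tag{23}$$

**Step 6: low frequencies carry little mass.** Let $\nu=W_t+\Lambda W+F$. By (6),
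$$[W,\nu]=0,\qquad[W+\phi,\ \nu+\phi_t+\Lambda\phi]=0.$$
Hence $\psi=[W,\phi]$ satisfies
$$\psi_t+\Lambda\psi=[W_t+\nu,\phi]+\big(\Lambda[W,\phi]-[W,\Lambda\phi]\big)-[\phi,\phi_t]-[\phi,\Lambda\phi].$$
By (3), the Fourier transform of the right side is bounded by
$$C\big(\delta t^{-1/2}m+m\|\phi_t\|+|\xi|m^2\big).$$

On $[0,\frac14]$ we use $m\le Mt^{-1/4}$, $\|\phi_t\|\le\|U_t\|+2\delta t^{-1/2}$ and $D\le\delta$. They show that the time integral of this bound is at most $C(\delta M+|\xi|M^2)$. On $[\frac14,t_2]$ we use $m\le2M$ and (23). For $\frac12\le t\le t_2$, Duhamel's formula then gives
$$\big|\mathcal F\big(\psi(t)-S_t\psi(0)\big)(\xi)\big|\le\frac{C\delta M}{1+|\xi|}+CM^2.$$

Next we bound the initial term. Since $W_0$ commutes with $h$, we have $\psi(0)=[W_0,(1-S_r)U_0]$. For $\varphi\in L^2$ and $t\ge\frac12$,
$$|\langle S_t\psi(0),\varphi\rangle|\le r\|U_0\|_{\dot H^{1/2}}\big\|[W_0,S_t\varphi]\big\|_{\dot H^{1/2}}\le Cr\|\varphi\|,$$
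because $\dot H^{1/2}\cap L^\infty$ is an algebra. By (20), $\|S_t\psi(0)\|\le C\delta M$.

As $|X|\ge1$, Plancherel now gives
$$\|S_\rho\psi(t)\|\le C\delta M+CM^2\rho^{-1/2}\qquad(0<\rho\le1).$$
The same bound holds for $S_\rho\phi$. Indeed, $U^2=W^2=I$ implies $\phi=\frac12W(\psi-\phi^2)$. By (2) and Duhamel's formula, the commutator of $S_\rho$ with multiplication by $W$ has norm at most $C\rho\|W'\|_\infty\le C\delta$. Finally, $\|S_\rho(W\phi^2)\|\le C\rho^{-1/2}m^2$.

Fix $\rho=\delta^{-1/4}M^2$, which is at most $1$ by (20). We have proved that
$$\|S_\rho\phi(t)\|\le C\delta^{1/8}M\qquad(\tfrac12\le t\le t_2).\tag{24}$$

**Step 7: the distance is almost constant.** By (23), there is $t_*\in(\frac12,1)$ with $\|\sigma(t_*)\|\le CM\le C\delta$. At this time, by (4),
$$\phi=S_\rho\phi+\int_0^\rho S_y\Lambda\phi\,dy,\qquad\Lambda\phi=Q(U,U)U+\big(\sigma-(1-P_U)\Lambda W\big).$$
The first term of $\Lambda\phi$ has $L^1$ norm at most $C$. The second has $L^2$ norm at most $C\delta$. Since $\|\min(|f|,\eta)\|^2\le\eta\|f\|_1$, the choice $\eta=\delta^{1/2}$ gives
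$$\|\min(|\phi|,\eta)\|\le\|S_\rho\phi\|+C(\eta\rho)^{1/2}+C\delta\rho\le C\delta^{1/8}M.$$

Apply Corollary 7 at time $t_*$, again with $2M$ in place of $M$. Here
$$b\le C\delta,\qquad\alpha\le CM^2,\qquad\gamma\le CM/\eta+C\delta^{1/8}\le C\delta^{1/8}.$$
Its first inequality and (22) give $\pi k\le\ell+2$, so $\pi k\le\ell$. Its second inequality therefore gives
$$e(t_*)\le C\delta^{1/24}M^2.$$
By (21) and Cauchy–Schwarz,
$$|m(t_2)-M|\le\int_1^{t_2}\|\phi_t\|\,dt\le C\delta^{1/48}M.\tag{25}$$

**Step 8: contradiction.** If $t_2=2$, then $m(t_2)\le2^{-1/4}M$ by (20).

If $t_2=\theta$, then $\phi(\theta)=w-W(\theta)$. By (5), (7) and (18), $\omega_{\phi(\theta)}(\rho)\le2\delta$. With (24), this gives
$$m(\theta)\le\|S_\rho\phi(\theta)\|+2\delta\rho^{1/2}\le C\delta^{1/8}M.$$

In both cases we contradict (25) when $\delta$ is small enough. ∎

## 5. Proofs of the main theorems

**Proof of Theorem 1.** The flow commutes with similarities of the ambient space, so we may assume $N=V\cap\mathcal G$. On the line, apply Lemma 3 and Theorem 8 with $F=0$.

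For a surface we use [DP, Lemma 2.6]. It states that each boundary component $\Gamma$ has a smooth diffeomorphism $\vartheta:\Gamma\to\mathbb R/2\pi\mathbb Z$ such that, on $\Gamma$,
$$\Lambda_\Sigma f=\vartheta'\cdot\big(\Lambda(f\circ\vartheta^{-1})\big)\circ\vartheta+R_\Gamma f.$$
Here $\vartheta'>0$ is the arclength derivative, and $R_\Gamma:\mathcal D'(\partial\Sigma)\to C^\infty(\Gamma)$ is sequentially continuous.

The first term is the derivative of the singular integral with kernel $\frac1{2\pi}\vartheta'(y)\cot\frac{\vartheta(x)-\vartheta(y)}2$. This kernel differs from the arclength Hilbert kernel of $\Gamma$ by a smooth function. Thus, in arclength coordinates, $\Lambda_\Sigma=\Lambda+R$ with $R$ smoothing.

The proof of Lemma 3(a), with $F=RU$, gives a unique local regular $N$-valued solution. Suppose its maximal time $T$ is finite. Since $U$ is bounded, $RU$ is bounded in every $H^k$. The energy identity of Step 1 in §4 shows that $U(t)$ converges in $L^2$ as $t\uparrow T$. Hence $F=RU$ lies in $C([0,T];H^k)$ for all $k$.

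On each boundary component, $U$ solves (6) with this $F$. By Theorem 8 it is regular on $[0,T]$. Local existence then continues it beyond $T$, a contradiction. ∎

**Proof of Theorem 2.** Here $U_t=-\tau$ and $\frac d{dt}E(U)=-\|\tau\|^2$. Choose $t_n\to\infty$ with $\|\tau(t_n)\|\to0$. By Proposition 6, $E_\infty=\lim E(U(t))$ lies in $\pi\mathbb Z$.

For large $t$, the difference $e=E(U)-E_\infty$ lies in $[0,1]$. Let $k$ be the integer of Proposition 6. If $\pi k\le E_\infty$, then $e\le C\|\tau\|^{7/6}$. Otherwise the first inequality in (8) bounds $\|\tau\|$ from below, and the same estimate holds. While $e>0$, we therefore have
$$-(e^{1/7})'=\tfrac17e^{-6/7}\|\tau\|^2\ge C^{-1}\|U_t\|.$$
If $e$ vanishes at some time, the solution is stationary from then on. Hence $\int_0^\infty\|U_t\|\,dt<\infty$. So $U(t)$ converges to a map $U_\infty$ in $L^2$, and weakly in $H^{1/2}$.

Finally, $[U,\Lambda U]=2U\tau$ tends to $0$ in $L^2$ along $t_n$. Its $m$-th Fourier coefficient is
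$$\sum_j\big(|m-j|-|j|\big)\hat U(j)\hat U(m-j),$$
which is a continuous function of $U\in L^2$. Therefore $[U_\infty,\Lambda U_\infty]=0$, which means that $U_\infty$ is half-harmonic. ∎
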